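\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbb T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[An Oka principle for quasiregular mappings]{Simply connected quasiregularly elliptic manifolds satisfy an Oka principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

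\begin{document}

\begin{abstract}
We characterize the sequences of maps between closed $n$-manifolds, $n\ge4$, with simply connected target and degrees tending to infinity, which are homotopic to quasiregular mappings of bounded distortion. The de Rham algebra of the target has to embed into $\bigwedge^*\R^n$, and the rational homotopy invariants of the maps have to grow at most at the rate set by the degree. If $N$ is such a target, then every map from an open oriented Riemannian $n$-manifold to $N$ is homotopic to a non-constant $K$-quasiregular mapping, where $K$ depends only on $N$.
\end{abstract}

\maketitle

\section{Introduction}

Our main result determines when the distortion of quasiregular mappings in prescribed homotopy classes can be kept bounded while the degree grows.

\begin{theorem}\label{thm:closed}
Let $M$ and $N$ be closed, connected, and oriented Riemannian $n$-manifolds, $n\ge4$, where $N$ is simply connected. Let $f_j\colon M\to N$ be continuous maps with $\deg f_j\to\infty$. The following are equivalent.
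\begin{enumerate}
\item There is $K\ge1$ such that $f_j$ is homotopic to a $K$-quasiregular mapping for all large $j$.
\item The graded algebra $H^*_\dR(N)$ embeds into $\bigwedge^*\R^n$, and
\[
\limsup_{j\to\infty}\frac{\norm{f_j}^n}{\deg f_j}<\infty.
\]
\end{enumerate}
\end{theorem}

Here a continuous map $f$ of class $W^{1,n}_{\mathrm{loc}}$ is \emph{$K$-quasiregular} if $\norm{Df}^n\le KJ_f$ almost everywhere. The number $\norm f$ measures the rational homotopy class of $f$. It is the infimum of those $\lambda$ for which the homomorphism induced by $f$ on a Sullivan model of $N$ can be deformed so that each generator of weight $w$ goes to a form of norm at most $\lambda^w$; see Section \ref{sec:structures}. For instance, if $N=\C P^k$ and $x$ generates $H^2(N;\Z)$, then $\norm f^2$ is comparable to the norm of $f^*x$ in $H^2_\dR(M)$. Thus, for each $\eps>0$, all large classes $a\in H^2(M;\Z)$ with $a^k[M]\ge\eps|a|^k$ are induced by quasiregular mappings $M\to\C P^k$ with a common bound on the distortion.

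On an open manifold there is no condition on the homotopy class, and the distortion does not depend on the domain.

\begin{theorem}\label{thm:oka}
Let $N$ be a closed, simply connected, and oriented Riemannian $n$-manifold, $n\ge4$, for which $H^*_\dR(N)$ embeds into $\bigwedge^*\R^n$. Then there is $K=K(N)$ such that every continuous map from a non-compact, connected, and oriented Riemannian $n$-manifold to $N$ is homotopic to a non-constant $K$-quasiregular mapping.
\end{theorem}

A manifold is \emph{quasiregularly elliptic} if it receives a non-constant quasiregular mapping from $\R^n$. Following Bonk--Heinonen \cite{BH} and Prywes \cite{Pr}, Heikkil\"a and Pankka \cite{HP} proved: \emph{The de Rham algebra of a closed quasiregularly elliptic $n$-manifold embeds into $\bigwedge^*\R^n$.} Hence, for closed simply connected manifolds, the hypothesis of Theorem \ref{thm:oka}, its conclusion, and quasiregular ellipticity are all equivalent. A single entire mapping therefore forces quasiregular mappings to exist on all open manifolds and in all homotopy classes. This is a counterpart of Gromov's Oka principle for elliptic complex manifolds \cite{GrOka}.

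Earlier constructions are of two kinds. Edmonds \cite{Ed} deforms maps of $3$-manifolds to branched coverings, and Rickman \cite{Ri} and Piergallini--Zuddas \cite{PZ} construct branched coverings of particular $4$-manifolds. These results concern one map at a time and give no bound on the distortion. The constructions of Peltonen \cite{Pe}, Drasin--Pankka \cite{DP}, and Pankka--Wu \cite{PW} control the distortion independently of the degree, but their targets are spheres and domains in spheres. The lack of a general method for producing quasiregular mappings from topological data is pointed out in \cite{MP} and \cite{DPT}.

\subsection{Lipschitz maps and self-maps}

An $L$-Lipschitz map between closed $n$-manifolds has degree $O(L^n)$. Theorem \ref{thm:closed} shows that maps attaining this order may be replaced by quasiregular ones.

\begin{corollary}\label{cor:lip}
Let $M$ and $N$ be as in Theorem \ref{thm:closed}. For each $c>0$ there are $K$ and $d$ such that every map $f\colon M\to N$ with $\deg f\ge\max\{d,c(\Lip f)^n\}$ is homotopic to a $K$-quasiregular mapping.
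\end{corollary}

\begin{corollary}\label{cor:self}
A closed simply connected $n$-manifold $N$, $n\ge4$, has $K$-quasiregular self-maps of arbitrarily large degree, for some $K$, if and only if $N$ is formal and $H^*_\dR(N)$ embeds into $\bigwedge^*\R^n$.
\end{corollary}

By Berdnikov--Guth--Manin \cite[Theorem C]{BGM}, these are exactly the scalable manifolds of Berdnikov and Manin \cite{BM}. The papers \cite{BM,BGM}, which treat Lipschitz maps into formal spaces, are the closest antecedents of the present one. Corollary \ref{cor:self} applies to $\#^2(\bS^2\times\bS^2)$. By a theorem of Kangasniemi \cite{Ka}, the self-maps of this manifold cannot be taken to be the iterates of one map.

\subsection{Idea of the proof}

Both theorems reduce to Theorem \ref{thm:realization}. It states that a homomorphism from the model of $N$ to the forms on a cubical manifold is realized by a quasiregular mapping if its volume on each cube is positive and comparable to the $n$th power of its size. We subdivide the cubes repeatedly, keeping this property, until the sizes are bounded. We then pass to a genuine map by Manin's shadowing principle \cite{Ma}, and deform it on each cube to one of finitely many branched coverings.

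The difficulty is to subdivide without loss in the constants. We show that, off a set of small measure, any homomorphism can be made \emph{Euclidean}, that is, a pull-back of the embedding $H^*_\dR(N)\to\bigwedge^*\R^n$. The exceptional set is supplied with volume from the Euclidean part, and the Euclidean part is made a branched covering of a torus. In the Euclidean part an error accumulates, since $N$ need not be formal. We push it into thin walls. A change of coordinates, which increases the distortion only by a summable amount, makes the distortion on the walls universally bounded, and the first construction applies to them again.

The self-similar cells in Section \ref{sec:model} are in the spirit of \cite{BM,BGM}. The change of coordinates is a laminate as in convex integration, and the transport of volume from infinity is the Ponzi scheme of Block and Weinberger \cite{BW}. The method is limited to simply connected targets, and it gives no explicit value of $K$.

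\subsection{Organization of the article}

Section \ref{sec:structures} sets up the models and states Theorem \ref{thm:realization}. Section \ref{sec:reduction} derives the results above from it. Sections \ref{sec:model}, \ref{sec:branched}, and \ref{sec:walls} contain three independent tools. They are combined in Section \ref{sec:tilings}, and Section \ref{sec:proof} completes the proof.

\section{Filtered models and structures}\label{sec:structures}

From now on $N$ is closed, simply connected, and oriented, $n\ge4$, $H=H^*_\dR(N)$, and $I=[0,1]$. The value of a constant $C$ may change from line to line.

Forms on polyhedra are flat forms in the sense of Whitney: the form and its exterior derivative are locally bounded and measurable. They form an algebra $\Omega^*$ computing real cohomology, restrict to subpolyhedra, and pull back under Lipschitz maps. On a compact polyhedral pair, an exact form has a primitive of comparable norm. See \cite[Section 2]{BM}.

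Let $\pi\colon(\Lambda V,d_0)\to(H,0)$ be the bigraded minimal model, $V=\bigoplus_{i\ge0}V_i$. Fix a homogeneous basis of $V$, whose members we call generators. A generator $v\in V_i$ has degree $|v|\ge2$ and \emph{weight} $w(v)=|v|+i$, and $d_0$ preserves the weight. By Halperin and Stasheff \cite{HS}, there are differentials
\[
d_t=d_0+td^{(1)}+t^2d^{(2)}+\cdots,
\]
where $d^{(k)}$ lowers the weight by $k$ and $d_tV_i\subset\Lambda V_{<i}$, and a quasi-isomorphism $m\colon(\Lambda V,d_1)\to\Omega^*(N)$ such that $m(z)$ represents $\pi(z)$ for $z\in\Lambda V_0$. Fix $\omega\in\Lambda V_0$ of degree $n$ with $\int_N\pi(\omega)=1$.

A \emph{$t$-structure} on $X$ is a homomorphism $\ph\colon(\Lambda V,d_t)\to\Omega^*(X)$. A \emph{homotopy} is a $t$-structure on $X\times I$. Only finitely many generators matter in the dimensions we use. The \emph{size} of $\ph$ and the distance between two structures are
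\[
s(\ph)=\max_v\norm{\ph(v)}_\infty^{1/w(v)},\qquad |\ph-\psi|=\max_v\norm{\ph(v)-\psi(v)}_\infty .
\]
For $f\colon M\to N$, we let $\norm f$ be the infimum of the sizes of the $1$-structures homotopic to $g^*m$, where $g$ is a smooth map homotopic to $f$. Clearly $\norm f\le C\max\{1,\Lip f\}$.

Let $\rho_\lambda$ be the automorphism $v\mapsto\lambda^{w(v)}v$. If $\ph$ is a $t$-structure, then $\ph\rho_\lambda$ is a $\lambda t$-structure. Given a $1$-structure $\ph$, a cube $Q$, and a \emph{scale} $\ell_Q$, we write $\ph_Q$ for $\ph\rho_{1/\ell_Q}$ pulled back to the unit cube. This is the \emph{normalized} structure; it is a $(1/\ell_Q)$-structure. The \emph{volume} of $\ph$ on an $n$-cube $Q$ is $\int_Q\ph(\omega)=\ell_Q^n\int\ph_Q(\omega)$.

A structure on the unit cube, or on its boundary, is \emph{$(L,B)$-fine} if
\[
\norm{\ph(v)}_\infty\le B^{w(v)}L^{-i}\qquad\text{for all generators }v\in V_i.
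\]
Equivalently, it has size at most $B/L$ on each cube of side $1/L$, rescaled to unit side. A bounded $0$-structure which factors through $\pi$ is fine for every $L$, with $B$ independent of $L$.

Suppose that $H$ embeds into $\bigwedge^*\R^n$. The homomorphisms $\iota\colon H\to\bigwedge^*\R^n$ with $\iota\pi(\omega)=dx_1\wedge\dots\wedge dx_n$ are injective by Poincar\'e duality. They form a non-empty real algebraic set defined over $\Q$, so we may fix one defined over a real number field. For a bounded closed $\R^n$-valued $1$-form $\theta$, let $\Phi_\theta$ be the $0$-structure obtained from $\iota\pi$ by substituting $\theta_k$ for $dx_k$. We call it \emph{Euclidean}. In dimension $n$ we regard $\theta$ as a matrix. Then $\Phi_\theta(\omega)=\det\theta$, and we put $K(\theta)=|\theta|^n/\det\theta$ where $\det\theta>0$.

\begin{lemma}\label{lem:perturb}
Let $X'$ be a subpolyhedron and strong deformation retract of a compact polyhedron $X$, and let $t,t',\eps\in I$. Let $\Phi$ be a $t'$-structure on $X$ of size at most $B$, and let $\psi$ be a $t$-structure on $X'$ with $|\psi-\Phi|_{X'}|\le\eps$. Then $\psi$ extends to a $t$-structure $\Psi$ on $X$ with $|\Psi-\Phi|\le C(\eps+|t-t'|)$, where $C=C(B,X,X')$.
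\end{lemma}

\begin{proof}
A piecewise linear deformation retraction gives a retraction $R$ and a bounded operator $\mathcal K$, whose values vanish on $X'$, with $\mathrm{id}-R^*=d\mathcal K+\mathcal Kd$. Define, by induction on $i$,
\[
\Psi(v)=\Phi(v)+R^*\bigl(\psi(v)-\Phi(v)\bigr)+\mathcal K\bigl(\Psi(d_tv)-\Phi(d_{t'}v)\bigr),\qquad v\in V_i.
\]
The argument of $\mathcal K$ is closed, so $d\Psi(v)=\Psi(d_tv)$. The estimate follows inductively.
\end{proof}

Taking $X'$ to be a point, we see that a bounded $t$-structure on a cube $F$ is within $Ct$ of a $0$-structure, and conversely. Taking $X=F\times I$ and $X'=F\times\{0\}\cup\partial F\times I$, we see that a bounded homotopy of this $0$-structure relative to $\partial F$ is followed, within $Ct$, by a homotopy of the $t$-structure relative to $\partial F$. We call this \emph{transferring} the homotopy.

Homotopies are extended from $\partial F$ to $F$ by pulling back along a retraction $F\times I\to F\times\{0\}\cup\partial F\times I$. This multiplies the size by at most a constant. The \emph{flux} of a homotopy $\Phi$ through an $(n-1)$-cell $F$ is $\int_{F\times I}\Phi(\omega)$. By Stokes' theorem, a homotopy changes the volume of an $n$-cube by the sum of the fluxes through its faces. The extension from $\partial F$ has zero flux through $F$.

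\begin{lemma}\label{lem:flux}
Suppose that a $t$-structure on $I^{n-1}$ vanishes on a fixed ball. If $|a|\le B$, there is a homotopy supported in this ball, of size at most $C(B)$, with flux $a+O(t)$. For $t=0$ it may be taken Euclidean on the ball.
\end{lemma}

\begin{proof}
Choose a smooth $\R^n$-valued map $g$ supported in the ball for which $(x,\tau)\mapsto\tau g(x)$ has total Jacobian $\pm1$ on $I^{n-1}\times I$, with the sign of $a$. Transfer the homotopy $\Phi_\theta$, where $\theta=|a|^{1/n}d(\tau g)$.
\end{proof}

Any structure can be made to vanish on a ball in a cell by pulling back along a map which collapses the ball and preserves all cells. This does not change volumes.

We use the following form of the shadowing principle \cite[Theorem 4.1]{Ma}. See \cite[Section 6]{BM} for flat forms and \cite[Section 1.6]{Ma} for infinite complexes.

\begin{theorem}[Manin]\label{thm:shadow}
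Let $m_Y\colon\mathcal M_Y\to\Omega^*(Y)$ be a minimal model of a simply connected finite complex. Let $X$ be a simplicial complex of dimension at most $n$ and of bounded geometry, with unit simplices. Let $\ph\colon\mathcal M_Y\to\Omega^*(X)$ be homotopic to $f^*m_Y$, and suppose that $\ph$ is bounded by $B$ on the generators. Then $f$ is homotopic to a $C$-Lipschitz map $g$ such that $g^*m_Y$ and $\ph$ are joined by a homotopy bounded by $C$ on the generators. Here $C$ depends only on $B$, $m_Y$, $n$, and the bounds on the local geometry of $X$.
\end{theorem}

We can now state the theorem to which our results reduce.

\begin{theorem}\label{thm:realization}
Suppose that $H$ embeds into $\bigwedge^*\R^n$. For every $C_0\ge1$ there are $K$ and $T$ with the following property. Let $X$ be an oriented piecewise linear $n$-manifold without boundary, divided into unit cubes, each of which meets at most $C_0$ others. Let $f\colon X\to N$ be locally Lipschitz, and let $\ph$ be a $1$-structure homotopic to $f^*m$. Suppose that the $n$-cubes have scales $\ell_Q\ge T$ such that $\ell_Q\le C_0\ell_{Q'}$ whenever $Q$ meets $Q'$, and
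\[
s(\ph_Q)\le1,\qquad\int\ph_Q(\omega)\ge1/C_0 .
\]
Then $f$ is homotopic to a locally Lipschitz map $g$ with $0<\norm{Dg}^n\le KJ_g$ almost everywhere.
\end{theorem}

\section{Reduction of the main results to Theorem \ref{thm:realization}}\label{sec:reduction}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Assume (2). Divide the simplices of a smooth triangulation of $M$ into cubes. The resulting cubical complex is bi-Lipschitz equivalent to $M$. Put $\ell=(\deg f_j)^{1/n}$. The class of $f_j$ contains a structure of size at most $C\ell$ and of total volume $\ell^n$. By Lemma \ref{lem:flux}, applied along a spanning tree of the dual graph, we may give all cubes the same volume up to $O(\ell^{n-1})$, keeping the size below $C\ell$. Theorem \ref{thm:realization} applies for large $j$ and gives (1).

Assume (1). The $K$-quasiregular representatives have unbounded degree, so they are not equicontinuous. The Miniowitz--Zalcman rescaling lemma \cite[Section 2]{BH} shows that $N$ is quasiregularly elliptic. Thus $H$ embeds by \cite{HP}.

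It remains to show that $\norm f\le C\ell$ when $f$ is $K$-quasiregular of degree $\ell^n\ge1$. This is clear if $N$ is a rational homology sphere, since then only the generator of degree $n$ matters. Otherwise $J_f$ satisfies the weak reverse H\"older inequality of \cite[Section 2]{Pr}, whose proof is local. Gehring's lemma gives $p>n$, independent of $f$, with $\norm{Df}_p\le C\ell$. Since $p>n$, we may replace $f$ by a homotopic smooth map with the same bound. The structure $\ph=f^*m\rho_{1/\ell}$, for which $t=1/\ell$, then satisfies $\norm{\ph(v)}_{p/|v|}\le C$ for $|v|\le n$.

We construct, by induction on $i$, a homotopy $\Phi(v)=\ph_\tau(v)+d\tau\wedge\eta_\tau(v)$ starting at $\ph$ with
\[
\norm{\ph_\tau(v)}_{p/|v|}+\norm{\eta_\tau(v)}_{p/(|v|-1)}+\norm{\ph_1(v)}_\infty\le C .
\]
Put $\Phi(v)=0$ if $|v|>n$. Otherwise, let $\beta_\tau$ be the integral over $[0,\tau]$ of the $d\tau$-component of $\Phi(d_tv)$. By H\"older's inequality $\norm{\beta_\tau}_{p/|v|}\le C$, and $d(\ph(v)+\beta_1)=\ph_1(d_tv)$. Let $\gamma$ be a bounded smooth primitive of $\ph_1(d_tv)$. The Hodge decomposition and the Sobolev inequality give
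\[
\ph(v)+\beta_1-\gamma=h-d\eta,\qquad \norm h_\infty+\norm\eta_{p/(|v|-1)}\le C,
\]
with $h$ harmonic. Set $\Phi(v)=\ph(v)+\beta_\tau+d(\tau\eta)$. Then $d\Phi(v)=\Phi(d_tv)$ and $\ph_1(v)=\gamma+h$. This completes the induction, and $\ph_1\rho_\ell$ shows that $\norm f\le C\ell$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lip}]
If the claim fails, there is a sequence $f_j$ with $\deg f_j\ge c(\Lip f_j)^n$ and $\deg f_j\to\infty$ such that $f_j$ is not homotopic to a $j$-quasiregular mapping. By \cite[Theorem 2.2]{BGM}, $L$-Lipschitz maps $M\to N$ have degree $o(L^n)$ unless $H$ embeds. So (2) of Theorem \ref{thm:closed} holds, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:self}]
If $N$ is formal and $H$ embeds, then $N$ has $C(k+1)$-Lipschitz self-maps of degree $k^n$ for infinitely many $k$, by \cite[Theorem C]{BGM} and \cite[Theorem A]{BM}. Corollary \ref{cor:lip} applies.

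Conversely, Theorem \ref{thm:closed} gives the embedding, together with bounded $t$-structures on $N$ of volume $1$ for which $t\to0$. Weak limits of flat forms respect $d$ and products \cite[Section 2]{BM}. So a subsequence converges to a $0$-structure of volume $1$. By Poincar\'e duality it is injective on cohomology, hence a quasi-isomorphism $(\Lambda V,d_0)\to\Omega^*(N)$. Thus $N$ is formal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:oka}]
Let $f\colon M\to N$ be smooth, where $(M,g)$ is non-compact. In this proof $C$ depends only on $N$.

Choose a proper Morse function $u\colon M\to[0,\infty)$ without local maxima. After an isotopy, $u$ is a constant plus $|x|^2-|y|^2$ in normal coordinates near each critical point. Precomposing with a radial homeomorphism there, we arrange that it is a constant plus a positive multiple of $(|x|^2-|y|^2)/|(x,y)|$. Then there is a smooth function $\mu>0$ with $\mu/C\le|\nabla u|\le C\mu$ off the critical points.

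Let $e>0$ be a smooth function on $[0,\infty)$ which is constant near the critical values. Put
\[
g'=(\mu/e(u))^2g,\qquad h=\int_0^u\frac{d\tau}{e(\tau)} .
\]
If $e$, $e'$, and $e''$ decay fast enough, then $h$ is proper, $g'$ has curvature bounded by $1$ and injectivity radius at least $1$, and $f$ is $1$-Lipschitz for $g'$. The function $h$ is $C$-Lipschitz for $g'$, so $g'$ is complete. From each point there is an infinite unit speed path along which $h$ increases at rate at least $1/C$: follow the gradient, and leave a critical point in an $x$-direction.

A complete manifold with these bounds has a triangulation whose simplices are $C$-bi-Lipschitz to the unit simplex \cite{Bo}; see also \cite{Pe}. Divide the simplices into cubes, and let $h_Q$ be the value of $h$ at the center of $Q$. Each cube $Q$ has a cube $p(Q)$ within distance $C$ with $h_{p(Q)}\ge h_Q+1$. Put $w_Q=(T'b^{h_Q})^n$, and define
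\[
F_Q=w_Q+\sum_{p(Q')=Q}F_{Q'} .
\]
The recursion is finite because $h\ge0$. The sum has at most $C$ terms, so $F_Q\le2w_Q$ if the constant $b$ is large.

Using Lemma \ref{lem:flux}, move the volume $F_Q$ from $p(Q)$ to $Q$ along a chain of at most $C$ cubes, simultaneously for all $Q$. The flux through a face of $Q$ is at most $Cw_Q$. We obtain a structure homotopic to $f^*m$ which has size at most $Cw_Q^{1/n}$ on $Q$ and, if $T'$ is large, volume at least $w_Q/2$. Theorem \ref{thm:realization} applies with $C_0$ depending only on $N$. Since $g'$ is conformal to $g$, the claim follows.
\end{proof}

In the rest of the article we assume that $H$ embeds into $\bigwedge^*\R^n$.

\section{Structures are Euclidean off a small set}\label{sec:model}

We first construct a formal complex which carries a structure that is Euclidean almost everywhere.

\begin{proposition}\label{prop:model}
There are a simply connected finite simplicial complex $Y$, a graded algebra $H'=H\otimes H''$, and a homomorphism $\psi\colon(H',0)\to\Omega^*(Y)$ inducing an isomorphism on cohomology, with the following property. If $F$ is a piecewise linear map from a cube to $Y$, then, locally on an open set of full measure, $F^*\psi\pi=\Phi_\theta$ with $\theta$ constant and $|\theta|\le C\Lip F$.
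\end{proposition}

\begin{proof}
Let $\iota$ be defined over $\mathbb K\subset\R$. Let $\bT$ be a torus with $H^1(\bT;\Q)=\mathbb K^n$. Its complex cohomology is a tensor product of copies of $\bigwedge^*\C^n$, indexed by the embeddings of $\mathbb K$. The tensor product of the conjugates of $\iota(H\otimes\C)$ is Galois invariant. Its real points therefore form a rationally defined algebra $H'=H\otimes H''$ of constant forms on $\bT$. It has no elements of degree one, and the inclusion of $H$ is Euclidean.

Choose an integer $k$ so large that, for each $j\le\dim\bT$, the interior of $I^{j+1}$ contains $k^j$ disjoint closed cubes of side $1/k$. Let $Y_0=\bT$, let $\psi$ be the inclusion, and let $r\colon Y_0\to Y_0$ be multiplication by $k$. We construct $Y_j$ from $Y_{j-1}$ by attaching $(j+1)$-cells. We extend $\psi$ and the piecewise linear map $r$ so that
\begin{equation}\label{eq:selfsimilar}
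r^*\psi(x)=k^{|x|}\psi(x)\qquad\text{for homogeneous }x\in H',
\end{equation}
so that $\psi$ is an isomorphism on cohomology in degrees at most $j$, and so that $H^i(Y_j;\R)=H^i(\bT;\R)$ for $i>j$. Then $Y=Y_{\dim\bT}$.

We need classes $\alpha\in\pi_j(Y_{j-1})$ with $r_*\alpha=k^j\alpha$ whose Hurewicz images form a basis of the annihilator of $H'$ in $H_j(Y_{j-1};\R)=H_j(\bT;\R)$. For $j=1$ take the coordinate circles; then $Y_1$ is simply connected. For $j\ge2$, the homomorphism $\psi$ is an isomorphism on cohomology below degree $j$ and is injective in all degrees. By the relative Hurewicz theorem for real homotopy types, the kernel of the induced map on $\pi_j(Y_{j-1})\otimes\R$ goes isomorphically onto this annihilator. The kernel is invariant under $r$ by \eqref{eq:selfsimilar}, so $r$ acts on it by $k^j$. The annihilator and this eigenspace of $r_*$ are rational. So the classes $\alpha$ exist, after taking multiples to remove torsion.

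For each $\alpha$, attach a cube $e=I^{j+1}$ by means of a simplicial mapping cylinder. On the cylinder define $r$ and $\psi$ through the projection to $Y_{j-1}$. Let $r$ map $k^j$ disjoint cubes of side $1/k$ in the interior of $e$ onto $e$ by homotheties. Since $r_*\alpha=k^j\alpha$, the map $r$ extends to a piecewise linear map from the rest of $e$ to the union of the cylinder and $Y_{j-1}$.

Iterating \eqref{eq:selfsimilar} defines $\psi(x)$ on $e$ outside a Cantor set. These forms are bounded, because a homothety of ratio $k$ multiplies the norm of $\psi(x)$ by $k^{|x|}$. They satisfy the relations of $H'$. To see that they are closed, note that $\psi(x)|_{\partial e}$ extends to a bounded closed form on $e$; in degree $j$ this holds because $\alpha$ annihilates $H'$. Using rescaled copies of this extension on the cubes of one generation, we obtain uniformly bounded closed forms which converge to $\psi(x)$ almost everywhere. The assertions on cohomology follow from the choice of the classes $\alpha$.

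Finally, the Cantor set meets every line in a null set. Hence a non-constant affine map into $e$ sends almost every point outside it. Near almost every point, some iterate of $r$ takes the map affinely into $Y_{j-1}$. If the $i$th iterate is used, it multiplies the Lipschitz constant by at most $Ck^i$, while \eqref{eq:selfsimilar} divides $\theta$ by $k^i$. The last assertion follows by induction on $j$.
\end{proof}

The minimal model of $Y$ is $\Lambda V\otimes\Lambda V''\to H'\to\Omega^*(Y)$, where $\Lambda V''$ is the minimal model of $H''$. We extend $0$-structures to it by zero on $V''$, and write $\psi$ also for the structure $\psi\pi$. The existence of $\psi$ says that $Y$ is scalable. So, by \cite[Theorem A]{BM}, a null-homotopic $L$-Lipschitz map $\partial I^j\to Y$ has a $C(L+1)$-Lipschitz extension to $I^j$.

\begin{lemma}\label{lem:refine}
For every $B$ there is $B'$ with the following property. Let $j\le n$, let $L\ge4$ be a power of two, and let $t\le t_0(B,L)$. Every $t$-structure $\ph$ on $I^j$ which has size at most $B$ and is $(L,B)$-fine on $\partial I^j$ is homotopic, relative to $\partial I^j$, to an $(L,B')$-fine structure. The homotopy has size at most $B'$. If $j=n-1$, its flux is at most $B't$ in absolute value.
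\end{lemma}

\begin{proof}
By transferring, it suffices to treat $t=0$. We may assume $j\ge2$, since structures vanish in lower dimensions.

The structure $\ph\rho_L$ is bounded on the $L$-fold subdivision of $\partial I^j$, and it is null-homotopic there. Theorem \ref{thm:shadow} and simplicial approximation give a null-homotopic $CL$-Lipschitz map $\partial I^j\to Y$, from a finite set depending on $B$ and $L$. Extend it to a $CL$-Lipschitz piecewise linear map $F$ which is constant on a fixed cube $I_0$. Let $\ph'$ be the structure which carries the shadowing homotopy in a boundary layer of width $1/L$, and a copy of $F^*\psi\rho_{1/L}$ inside the layer. It is $(L,C)$-fine and agrees with $\ph$ on $\partial I^j$.

Together $\ph$ and $\ph'$ form a bounded structure on $\partial(I^j\times I)$. Extend it inwards, one generator at a time in order of degree, using bounded primitives. The only obstruction occurs in degree $j$; it is a bounded vector $o\in\Hom(V^j,\R)$, where $V^j$ is the part of $V$ of degree $j$. Let $\beta_o$ be the structure on $I_0$ which sends $v\in V^j$ to $o(v)$ times a fixed bump form, and the other generators to zero. Inserting $\beta_o$ into $\ph'$ removes the obstruction, with the appropriate sign of the bump form.

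We replace $\beta_o$ by a fine structure. If $G\colon(I^j,\partial I^j)\to(Y,*)$ is piecewise linear, then $G^*\psi$ is homotopic relative to the boundary to $\beta_{[G]}$, and the vectors $[G]$ span $\Hom(V^j,\R)$. The additive group generated by the vectors $[G]\rho_{2^i}$, $i\ge0$, is invariant under $\rho_2$. It therefore contains a basis of $\Hom(V^j,\R)$ whose members are homogeneous for the weight. Each non-zero real multiple of such a vector is obtained from it, or from its negative, by some $\rho_\lambda$. Hence $\beta_o$ is boundedly homotopic to a structure consisting of boundedly many pieces $G^*\psi\rho_\lambda$ on disjoint cubes in $I_0$. Here $G$ belongs to a fixed finite set and $\lambda\le C$. This structure is $(L,C)$-fine.

If $j=n-1$, we finally cancel the flux by Lemma \ref{lem:flux}, in an unused part of $I_0$.
\end{proof}

\begin{lemma}\label{lem:blocks}
For every $B$ there is $B''$ with the following property. Let $\eps>0$, and let $L$ be a sufficiently large power of two. Every $0$-structure on $I^n$ which has size at most $B$ and is $(L,B)$-fine on $\partial I^n$ is homotopic, relative to $\partial I^n$, to an $(L,B'')$-fine structure which is Euclidean on a finite family of \emph{blocks}. The blocks are disjoint closed dyadic cubes in the interior of $I^n$, of total measure at least $1-\eps$, and on each of them $\theta$ is constant with $|\theta|\le B''$. The family of blocks belongs to a finite list depending only on $B$ and $\eps$, and the size of the homotopy is bounded in terms of $B$, $\eps$, and $L$.
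\end{lemma}

\begin{proof}
Apply the construction of Lemma \ref{lem:refine} with a factor $L_1$ for which the boundary layer has measure less than $\eps/2$. Outside the layer the result consists of pieces $F^*\psi\rho_\lambda$, with $F$ in a finite set and $\lambda\Lip F\le C$. Proposition \ref{prop:model} provides the blocks. On both boundary components of the layer the structure is already $(L,C)$-fine. Apply Lemma \ref{lem:refine}, with the factor $L/L_1$, to the other cells of side $1/L_1$ in the layer, in order of dimension.
\end{proof}

\section{Deformation to branched coverings}\label{sec:branched}

In this section we prove the relative existence theorem for branched coverings that we need. No bound on the distortion is claimed here.

\begin{proposition}\label{prop:branched}
For every $m_0$ there is $D=D(n,m_0)$ with the following property. Let $W$ be a compact, connected, and oriented $n$-manifold with boundary, and let $Z$ be a closed, connected, and oriented smooth $n$-manifold. Let $f\colon W\to Z$ be surjective on fundamental groups. Suppose that $f|_{\partial W}$ is at most $b$-to-one, that it is semialgebraic or a self-transverse immersion, and that $\deg(f,y)\ge D(1+b)$ for all $y\notin f(\partial W)$.
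\begin{enumerate}
\item[(a)] Suppose that $W$ is a triangulated cube with at most $m_0$ simplices at each vertex, and that $f$ is a smooth embedding on each simplex. Then $f$ is homotopic relative to $\partial W$ to a Lipschitz map whose Jacobian has a positive lower bound almost everywhere.
\item[(b)] Suppose that $W$ is smooth, that $f$ is an immersion near $\partial W$, and that $Df$ extends from there to an orientation preserving bundle isomorphism $TW\to f^*TZ$. Then $f$ is homotopic, relative to a neighborhood of $\partial W$, to a map which is an orientation preserving immersion outside a closed submanifold $\Sigma$ of codimension two. The new map immerses $\Sigma$, and it is the twofold winding $re^{i\tau}\mapsto re^{2i\tau}$ on the normal discs.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (a) we work with piecewise smooth manifolds and maps, and call the simplices on which $f$ reverses orientation \emph{negative balls}. In case (b) we first apply the wrinkling theorem of Eliashberg and Mishachev \cite[Theorem 1.5A]{EM}. After a homotopy relative to a neighborhood of $\partial W$, the map $f$ is then an immersion outside finitely many disjoint balls, which we again call negative. Near each of them $f$ is equivalent to
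\[
(y,z)\mapsto\bigl(y,\,z^3+3(|y|^2-1)z\bigr),\qquad (y,z)\in\R^{n-1}\times\R,
\]
near the unit ball. In both cases $f$ embeds each negative ball and preserves orientation elsewhere.

We change $f$ by homotopies, and $W$ by surgeries. Each surgery takes place in a set which is mapped into a ball of $Z$, so $f$ extends over its trace. Until Step 3, each point of $W$ will have a neighborhood on which $f$ is at most $m_1$-to-one, where $m_1=\max\{m_0,3\}$. A \emph{clean sheet} over an open set $U\subset Z$ is an open set in the interior of $W$, disjoint from the negative balls, which $f$ maps diffeomorphically onto $U$.

\emph{Step 1: Clean sheets.} Let $U_1,\dots,U_k$ be sufficiently small open balls or cubes in $Z$, each meeting at most $C(n)$ others, and let $U_i'\Subset U_i$. We claim that, after a homotopy which fixes a prescribed negative ball, there are disjoint clean sheets over all the sets $U_i'$.

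The \emph{clusters} over an open set $U$ form the finest partition of $f^{-1}(U)$ into unions of components such that each negative ball meets at most one member. In case (b), use small disjoint neighborhoods of the negative balls in this definition. By compactness, if $U$ is small, then $f$ is at most $3m_1$-to-one on each cluster. Moreover, the clusters meeting $\partial W$ contain at most $3m_1b$ points of each fiber. So there are at least $D/(3m_1)-1$ clusters of positive degree which avoid $\partial W$ and the prescribed ball, provided that $D\ge3m_1$.

A given cluster over $U_i$ meets at most $3m_1$ clusters of positive degree over $U_j$. Indeed, these all lie in one cluster over $U_i\cup U_j$, and each contains a point over a generic point of $U_j$. If $D$ is large, we can therefore choose disjoint clusters of positive degree, one over each $U_i$. The $i$th cluster contains a clean sheet over some tiny ball. On this cluster, postcompose $f$ with a diffeomorphism, isotopic to the identity with compact support in $U_i$, which stretches the tiny ball over $U_i'$. Each negative ball is moved as a whole, so the properties of $f$ persist. This proves the claim.

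\emph{Step 2: Removing the negative balls.} To \emph{splice} two clean sheets along an $(n-1)$-disc over which both lie, cut them along the disc and reglue them crosswise. This is a $0$-surgery, and it creates twofold branching over the boundary of the disc. Given disjoint clean sheets over overlapping boxes $(a_1,a_3)\times S$ and $(a_2,a_4)\times S$, a splice gives a clean sheet over $(a_1,a_4)\times S'$, where $S'$ is a slightly smaller box than $S$.

Let $L$ be a negative ball. Its image lies in a box in some chart. Cover the box by the slightly enlarged cubes of a fine grid and apply Step 1. Splice the cubes into rows, the rows into layers, and so on. We obtain a clean sheet over a neighborhood of $f(L)$. Let $L'$ be the copy of $f(L)$ in it. Remove the interiors of $L$ and $L'$, and identify their boundaries by $f$.

This is a $0$-surgery which removes one negative ball. In case (a), we may view the result as inserting a shell around $L'$ as a collar inside $L$. So the surgery takes place in the interior of $W$ even if $L$ meets $\partial W$, and the local multiplicities do not increase. In case (b), the folds on $\partial L$ disappear and the equator $\{z=0,\ |y|=1\}$ becomes a locus of twofold branching. Both facts, and the smooth type of the surgery, can be read off in the $(|y|,z)$-half-plane, since the operation is invariant under rotations of $y$. After finitely many repetitions no negative balls remain.

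\emph{Step 3: Enlarging the monodromy.} Apply Step 1 to a fine cover of $Z$ of bounded overlap, with each ball repeated three times. Now every point of $Z$ has three interior preimages at which $f$ is a local homeomorphism. The set $Z\setminus f(\partial W)$ has finitely many components, which we call \emph{chambers}. In each chamber choose a small ball over which $f$ is a smooth covering, and splice every pair of sheets over it, along disjoint discs. We call the resulting branch loci \emph{special}.

Denote the present manifold by $W'$ and its universal cover by $\widetilde W$. Let $Z_0$ be the complement in $Z$ of the image of the branch set; this image has codimension two. By a \emph{sheet} over $y\in Z_0$ we now mean an interior point of $f^{-1}(y)$. A \emph{pair path} consists of two distinct lifts, in the interior of $W'$, of one path in $Z_0$. Let $x,x'\in\widetilde W$ lie over distinct sheets over the same point. Write $x\sim x'$ if they are the initial points of lifts to $\widetilde W$ of a pair path, and these lifts converge to a common point over a special branch locus. This relation is symmetric, invariant under deck transformations, and preserved along pair paths. Given $x$, every other sheet has a point $x'$ over it with $x\sim x'$, because every two sheets over a chamber have been spliced.

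Suppose that $x\sim x'\sim x''$ lie over three distinct sheets. We claim that $x\sim x''$. Move $(x,x')$ along a generic pair path towards the special locus, and let $x''$ follow. Before the projected path crosses $f(\partial W)$, the point $x''$ can be moved to a third sheet which survives the crossing. To do this, make a detour within the chamber around the special locus joining its sheet to the desired one. The detour returns $x$ and $x'$ to their positions. At the end of the path, a small loop around the branch locus exchanges $x$ and $x'$ and fixes $x''$. Since $x'\sim x''$ has been preserved throughout, we get $x\sim x''$ there, and hence also at the start.

Let $\approx$ be the equivalence relation generated by $\sim$. If $x\sim x'\sim x''$ and $x,x''$ lie over the same sheet, the claim allows us to replace $x'$ by a point over any other sheet. It follows that every chain can be shortened to at most two steps.

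Each class of $\approx$ has a representative over every sheet, so the classes form a covering space of $Z_0$. Small loops have trivial monodromy, because every point of $Z$ has an unbranched interior preimage. Thus the monodromy factors through $\pi_1(Z)$. If $g\in\pi_1(W')$ has trivial image in $\pi_1(Z)$, we conclude that $x\approx gx$. So $x\sim x'\sim gx$ for some $x'$. Concatenating the two pair paths gives a pair path from one special branch point to another, whose two strands form a loop freely homotopic to $g^{\pm1}$.

\emph{Step 4: Cancelling the handles.} The trace of all surgeries so far is $W\times I$ with finitely many $1$-handles attached. For each handle choose a loop in $W'$ which passes once through it and through no other. Since $f_*\pi_1(W)=\pi_1(Z)$, we may assume that its image is null-homotopic. Represent these loops as in Step 3. By general position, their images are disjoint embedded arcs.

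Near one such loop, $f$ is a twofold covering $\bS^1\times D^{n-1}\to D^n$ branched over two parallel $(n-2)$-discs. We use a move of Montesinos \cite{Mo}. Replace this covering by the twofold covering $D^2\times\bS^{n-2}\to D^n$ branched over $D^1\times\bS^{n-3}$, which has the same boundary values. Both coverings are quotients of parts of $\partial(D^2\times D^{n-1})$ by the involution which changes the sign of one coordinate in each factor.

This operation is surgery on the loop. Since $n\ge4$, homotopic families of disjoint loops are isotopic. So the new $2$-handles cancel the $1$-handles, and the total trace is $W\times I$ relative to $\partial W$. The map on the trace is the required homotopy. The final map preserves orientation and consists of finitely many non-degenerate pieces and twofold windings.
\end{proof}

\section{Reduction of distortion along walls}\label{sec:walls}

The next lemma makes the distortion universally bounded near a separating set, at an arbitrarily small cost elsewhere. We write $aQ$ for the cube concentric with $Q$ and $a$ times as large.

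\begin{lemma}\label{lem:walls}
There is $K_1=K_1(n)$ such that, for every $K$, there is $C$ with the following property. Let $Q$ be a unit cube, $B\ge1$, and $0<\eta<1/C$. Let $\theta$ be a smooth $\R^n$-valued $1$-form on $\frac32Q$ with $\det\theta>0$, $K(\theta)\le K$, and $|\nabla\theta|\le B|\theta|$. Put $\delta=\eta^C/B$.

Then there are a $C$-bi-Lipschitz diffeomorphism $\Psi$ of $\frac32Q$ and a compact set $E$ separating $\frac98Q$ from $\partial(\frac{11}8Q)$ such that $\theta'=\Psi^*\theta$ satisfies
\[
K(\theta')\le(1+\eta)K(\theta)\circ\Psi,\qquad|\nabla\theta'|\le|\theta'|/\delta,
\]
and $K(\theta')\le K_1/2$ on the $\delta$-neighborhood of $E$. The map $\Psi$ moves points by at most $\eta$ and is isotopic to the identity with compact support.
\end{lemma}

\begin{proof}
We begin with an elementary move. Let $q$ be a cube, rescaled to unit side. Suppose that a unit vector $e$ is \emph{$\eps$-small} on $10nq$, meaning that $|\theta e|\le\eps|\theta|$ there. Choose an orthonormal basis $u_1,\dots,u_n$ with $\langle e,u_k\rangle=n^{-1/2}$. Let $R$ be the cube of side $4\sqrt n$ concentric with $q$, with edges parallel to this basis. Let $l_1,\dots,l_{2n}$ be the affine functions which vanish on the faces of $R$ and have gradients among the $u_k$.

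Fix a bounded smooth function $\sigma$ with $0\le\sigma'\le8\sqrt n$ and $\sigma'=8\sqrt n$ on $[-1,1]$. Fix a cutoff $\chi$ supported in $10nq$ and equal to $1$ near $R$. For small $\delta_0$ put
\[
\Psi(x)=x+\tau(x)e,\qquad\tau=\chi\sum_k\delta_0\,\sigma(l_k/\delta_0),\qquad y=\chi\sum_k\sigma'(l_k/\delta_0).
\]
Then $|\nabla\tau|\le y+C\delta_0$ and $\partial_e\tau\ge y/\sqrt n-C\delta_0$. Thus $\Psi$ is a $C(n)$-bi-Lipschitz diffeomorphism, and
\[
\frac{K(\Psi^*\theta)}{K(\theta)\circ\Psi}\le\frac{(1+\eps y+C\delta_0)^n}{1+y/\sqrt n-C\delta_0}.
\]
Note that $0\le y\le16n^{3/2}$. If $\eps\le\eps(n)$, the ratio is at most $1+C\delta_0$ everywhere, and at most $1/3$ within distance $\delta_0$ of $\partial R$. Moreover, a vector which was $\eps$-small before the move is $C(n)\eps$-small after it.

Suppose now that $E$ is a separating set, that $K(\theta)\le K'$ on its $\delta_1$-neighborhood, and that $|\nabla\theta|\le|\theta|/\delta_1$. Cover $E$ by cubes $q$ of a grid whose mesh is a small multiple of $\delta_1$. Color them with $C(n)$ colors so that the cubes $20nq$ of each color are disjoint. Let $\eps_0=\eps_0(n)$ be small. If no vector is $\eps_0$-small at any point of $20nq$, then $K(\theta)\le\eps_0^{1-n}$ there. Otherwise some vector is $2\eps_0$-small on all of $20nq$, since $\theta$ is nearly constant.

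Perform the elementary move for all cubes of the second kind, color by color. The required smallness survives, because the number of colors is bounded. For cubes of the first kind choose any such $R$, and make no move. The sets $\partial R$, pulled back by the later moves, form a new separating set, since they enclose $E$. On its $(\delta_0\delta_1/C)$-neighborhood the distortion is at most $\max\{K'/2,2\eps_0^{1-n}\}$. The gradient bound holds with $\delta_0\delta_1/C$ in place of $\delta_1$.

Start from $E=\partial(\frac54Q)$ and $\delta_1=1/(1000B)$, take $\delta_0=\eta/C$, and repeat $\lceil\log_2K\rceil$ times. The lemma follows with $K_1=4\eps_0^{1-n}$.
\end{proof}

\section{Refinement of tilings}\label{sec:tilings}

We first record the pattern which will supply volume to the cubes that are not Euclidean.

\begin{lemma}\label{lem:pattern}
Let $Q$ be a cube which is a union of unit lattice cubes. Let $U$ be a union of lattice cubes which avoids $\partial Q$ and is within distance $100n$ of every point of $Q$. Then there is a smooth map $P\colon Q\to\R^n$, vanishing near $\partial Q$, such that
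\begin{enumerate}
\item $\norm P_{C^2}\le C$;
\item on the $(1/C)$-neighborhood of $\partial U$, we have $\det DP\ge1/C$, and $DP$ is null-homotopic as a map to $GL_n^+(\R)$;
\item $\int_q\det DP\ge1$ for every lattice cube $q\not\subset U$.
\end{enumerate}
Here $C=C(n)$.
\end{lemma}

\begin{proof}
By Hirsch's theorem \cite{Hi}, the punctured torus immerses in $\R^n$ with derivative homotopic to the identity matrix. So there is a smooth periodic map which satisfies (2) near the whole $(n-1)$-skeleton of the lattice. Cut it off within distance $1/4$ of $\partial Q$. Then (1) and (2) hold.

Near the center of an interior face the map is an embedding. Push a small disc of the face by an isotopy of the target, fixing its boundary, and extend the change to a neighborhood of the disc. The map remains an immersion near the face, in the same regular homotopy class. The volume swept out by the disc may be any real number, and it is moved from one adjacent cube to the other. Move a fixed large integer volume from $U$ to each other cube along a shortest chain of cubes. Each face is used boundedly many times, so finitely many local modifications suffice.
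\end{proof}

Increase $K_1$ so that it exceeds $2^{n+2}$ and four times the distortion of $DP$ in (2). Let $X$ and $C_0$ be as in Theorem \ref{thm:realization}, and let $\ph$ be a $1$-structure on $X$. We consider locally finite partitions of parts of $X$ into dyadic cubes. The side of a cube $Q$ is denoted by $r_Q$, and a \emph{step} leads from a cube to a cube which meets it.

A \emph{tiling} is such a partition in which each cube has a scale $\ell_Q$ and is labelled \emph{general} or \emph{Euclidean}, subject to the following conditions.
\begin{itemize}
\item[(T1)] For cubes which meet, the ratio of the sides is at most $A$ and the ratio of the scales is at most $A'$. If both are Euclidean, the ratio of the sides is at most $2$.
\item[(T2)] On a general cube, $s(\ph_Q)\le1$ and $\int\ph_Q(\omega)\ge c$.
\item[(T3)] The Euclidean cubes avoid the $(n-1)$-skeleton of $X$. On their union there is a smooth closed form $\theta$ with $\det\theta>0$. On each of them, $\ell_Q=C_1r_Q\max_Q|\theta|$ and
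\[
r_Q|\nabla\theta|\le\frac{|\theta|}{10n},\qquad K(\theta)\le K_2(1+\ell_Q^{-\gamma}),\qquad|\ph_Q-(\Phi_\theta)_Q|\le\ell_Q^{-1/2}.
\]
\item[(T4)] On Euclidean cubes within $10$ steps of a general cube, $K(\theta)\le K_1$.
\end{itemize}
The constant $C_1$ is chosen so that $s((\Phi_\theta)_Q)\le1/2$. The scales of Euclidean cubes which meet have ratio at most $3$. We take $A'\ge C_0$ and $c\le1/C_0$, so the original cubes of $X$ form a tiling by general cubes. We also take $c$ small enough for the following to hold.
\begin{itemize}
\item[$(*)$] Suppose that, on a cube $Q$, we have $K(\theta)\le2K_1$ and $|\theta|$ varies by a factor of at most $4$. If $\ell_Q$ is defined as in (T3) and $\ph_Q$ is sufficiently close to $(\Phi_\theta)_Q$, then $Q$ satisfies (T2).
\end{itemize}

\begin{proposition}\label{prop:tiling}
There are constants $A$, $A'$, $c$, and $K_2$, depending on $N$ and $C_0$, such that for every $\beta>0$ there is $\gamma>0$ for which the following holds when $T$ is large. Let $\cQ$ be a tiling of a closed region in $X$, with all scales at least $T$. Call a cube \emph{outer} if it is within $30$ steps of a cube meeting the boundary of the region. After a homotopy of $\ph$ supported in the region, we have:
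\begin{enumerate}
\item the cubes which are not outer are subdivided into a tiling, and each new cube $Q'\subset Q$ satisfies
\[
\ell_Q^{1-\beta}\le\ell_{Q'}\le\ell_Q/(A')^{40},\qquad r_{Q'}\ge\ell_Q^{-\beta}r_Q;
\]
\item each outer cube satisfies $s(\ph_Q)\le\ell_Q^\beta$ and $\int\ph_Q(\omega)\ge\ell_Q^{-\beta}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first ignore the boundary of the region. The proof has two parts. The constants $A$, $A'$, and $c$ are fixed first, by (b), (c), and (e) of Part 2. Next come the auxiliary constants $\eps$ and $L$ of Part 2, and then $K_2$, which is determined in (e). Finally we choose $\gamma$ and $T$.

\smallskip
\emph{Part 1: The Euclidean cubes.} Call a Euclidean cube \emph{deep} if all cubes within $10$ steps of it are Euclidean. For deep $Q$, the cube $\frac32Q$ is covered by $Q$ and its neighbors. Color the deep cubes with boundedly many colors so that the cubes $\frac32Q$ of each color are disjoint. Apply Lemma \ref{lem:walls} color by color, with $\eta=\ell_Q^{-\gamma}$, and pull back both $\theta$ and $\ph$. We suppress the index $Q$, since sides and scales of nearby cubes are comparable.

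Now $K(\theta)\le K_2(1+C\ell^{-\gamma})$, and each deep cube is enclosed by a wall in $\frac32Q$. There is $\delta=\ell^{-C\gamma}\le\ell^{-2\gamma}$ such that $r|\nabla\theta|\le|\theta|/\delta$, and such that $K(\theta)\le K_1$ within distance $\delta r$ of the walls. Let $\Omega$ be the set of points which are enclosed by some wall and lie on no wall. In the rest of the Euclidean region, $K(\theta)\le2K_1$ by (T4).

Each component of $\Omega$ lies in some $\frac32Q$. There, in the normalization of $Q$, the structure $\ph$ is within $C\ell^{-1/2}$ of $\Phi_\theta$. Lemma \ref{lem:perturb} gives a $(1/\ell)$-structure $\ph^\flat$ within $C/\ell$ of $\Phi_\theta$. Applied to
\[
\tfrac32Q\times\{0,1\}\cup\{\text{point}\}\times I\subset\tfrac32Q\times I,
\]
it also gives a homotopy from $\ph$ to $\ph^\flat$ within $C\ell^{-1/2}$ of the constant homotopy of $\Phi_\theta$. Choose a $(C/\delta r)$-Lipschitz cutoff which vanishes outside the component and equals $1$ at its points at distance at least $\delta r/4$ from the walls. Replace $\ph$ by the pull-back of the homotopy along the graph of this cutoff.

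Divide the cubes meeting the sets $\frac32Q$ into cubes whose side is a small multiple of $\delta r$. Subdivide their neighbors as little as possible to restore the side ratio $2$. This does not reach the neighbors of general cubes. Give the new cubes the scales in (T3). Label as Euclidean those on which a cutoff equals $1$, and label all other cubes general.

Renormalizing to the small cubes multiplies errors by at most $\delta^{-C}$. If $\gamma$ is small, the new general cubes therefore satisfy (T2), by $(*)$. On the new Euclidean cubes the error is now at most $\ell^{-3/4}$. Their scales are at most $\ell^{1-\gamma}$, so the distortion bound in (T3) holds again for large $T$. Those which meet a general cube are close to a wall, so $K(\theta)\le K_1$ on them.

\smallskip
\emph{Part 2: The general cubes.} Let $\eps>0$ be small, and let $L$ be a large power of two. Terms $O(1/\ell)$ may depend on $\eps$ and $L$.

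(a) \emph{Blocks.} The faces of the cubes which are not subdivided by smaller faces form a cell complex. On the Euclidean cubes the normalized structure is $(L,1)$-fine when $T$ is large. Apply Lemma \ref{lem:refine} to all other cells of dimension at most $n-1$, in order of dimension, and extend the homotopies. The normalized volumes change by $O(1/\ell)$.

Then apply Lemma \ref{lem:blocks} on each general cube $Q$, and transfer. Now $\ph_Q$ is within $O(1/\ell)$ of an $(L,B)$-fine $0$-structure $\ph^0$ which is Euclidean on blocks of total measure at least $1-\eps$, with $|\theta|\le B$ on the blocks. The constant $B$ does not depend on $\eps$ or $L$.

(b) \emph{Amplitudes.} Divide every cube into $L^n$ \emph{fine} cubes, and each of these into $8^n$ \emph{small} cubes. Let $J$ be a large integer, with $L$ much larger still. Pull back by a cell preserving piecewise linear map which retracts the small cubes within $J$ steps of the Euclidean region into that region, and which is the identity outside a comparable neighborhood. Its Lipschitz constant depends only on $A$ and $n$. It changes neither the volumes nor the structure on the blocks.

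For a small cube $q\subset Q$, put $b(q)=B\ell_Q/L$ if $q$ is more than $J$ steps from the Euclidean region. Otherwise put $b(q)=\ell_{Q'}/L$, where $Q'$ is a nearest Euclidean cube. The size of $\ph$ on $q$ is at most $C(A)b(q)$. Let
\[
a(q)=\sup_{q'}\,(1+\eps_1)^{-d(q,q')}b(q'),
\]
where $d$ counts steps and $\eps_1=\eps_1(N)$ is small. Then $a$ changes by a factor of at most $1+\eps_1$ in one step. It is comparable to $\ell_Q/L$, with constants independent of $\eps$ and $L$. If $J$ is large in terms of $B$, $A'$, and $\eps_1$, then $a(q)\le4b(q)$ for the small cubes meeting the Euclidean region. Interpolate $a$ to a smooth, slowly varying function on each general cube.

(c) \emph{Supplying volume.} From now on we work in one general cube $Q$, relative to $\partial Q$, with $\ph^0$ and $a$ normalized by $\ell_Q$. Let $G$ be the union of the blocks and of all edges of fine cubes at distance at least $2/L$ from $\partial Q$. Call an edge of $G$ \emph{free} if it is not in a block. On each free edge choose a smooth $\R^n$-valued $1$-form supported in its interior. These forms will be specified in (d) and will be as small as we please. Together with the forms on the blocks they give a closed form $\theta$ on $G$. Since structures vanish on edges, $\ph^0|_G=\Phi_\theta$.

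Let $U$ be the union of the small cubes meeting $G$, and let $U^+$ be the union of those meeting $U$. Choose a smooth $C(n)$-Lipschitz map $\kappa\colon Q\to Q$ which fixes $\partial Q$ and preserves the fine cubes. We require that, outside the boundary layer of fine cubes, it be a product of maps of the line which collapse the $1/(4L)$-neighborhood of each point of $L^{-1}\Z$. Then $\kappa(U^+)\subset G$, and $\kappa^*\theta$ is smooth on $U^+$. Replace $\ph^0$ by $\kappa^*\ph^0$.

Let $P$ be given by Lemma \ref{lem:pattern} for the grid of small cubes, and let $p=\mu aP$, where $\mu$ is a large constant. Consider the homotopy $\Phi_{d(\tau p)}$ on $Q\times I$. On $Q\times\{0\}$, $U^+\times I$, and $\partial Q\times I$ prescribe, respectively,
\[
\kappa^*\ph^0,\qquad\Phi_{\kappa^*\theta+d(\tau p)},\qquad\text{the constant homotopy}.
\]
Normalized on a small cube $q$ by the scale $\mu a(q)$, these data are within $C(A)/\mu$ of $\Phi_{d(\tau p)}$. Lemma \ref{lem:perturb}, applied cell by cell, extends them to a homotopy with the same kind of bound.

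Fix $\eps_1$ small and $\mu$ large in terms of $N$ and $A$. At the end of the homotopy, each small cube $q\not\subset U$ has size at most $C_2\mu a(q)$ and volume at least $\frac12(\mu a(q))^n$, where $C_2=C_2(N)$. With the scale $2C_2\mu a(q)\ell_Q$ it satisfies (T2), with room to spare, if $c$ is small in terms of $N$.

On $U$ the structure is $\Phi_{\theta'}$, where $\theta'=\kappa^*\theta+dp$. In a collar of $\partial U$, whose width is a fixed fraction of the side of a small cube, $\theta'$ is close to $\mu a\,dP$. There $K(\theta')\le K_1/2$, and $|\nabla\theta'|/|\theta'|$ is bounded by $C(n)$ divided by that side.

(d) \emph{Branching.} Let $W\subset U$ be a smooth connected domain whose boundary runs through the middle of this collar. It contains the blocks. On $Q\setminus W$, which has measure at most $\eps$, the volume density is bounded independently of $\eps$ and $L$. The total volume is at least $c-O(1/\ell)$. So we can fix $\eps$ such that
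\[
\int_W\det\theta'\ge c/2 .
\]

Let $\zeta>0$ be small. Map each block to the torus $\R^n/\zeta\Z^n$ by a primitive of $\theta$, and map the other vertices of $G$ to the origin. Map the free edges to paths of length $O(\zeta)$, letting some of those near $\partial Q$ run around the generating loops. This specifies $\theta$ on the free edges. Now $\theta'=dh$ for a map $h\colon W\to\R^n/\zeta\Z^n$ which is surjective on fundamental groups.

After a small perturbation of $\partial W$, the immersion $h|_{\partial W}$ is self-transverse. The degree function of $h$ has mean $\zeta^{-n}\int_W\det\theta'$. Its oscillation is $O(\zeta^{1-n})$, since a short generic path in the torus crosses $h(\partial W)$ at most this many times. For small $\zeta$, Proposition \ref{prop:branched}(b) therefore applies; the bundle condition follows from Lemma \ref{lem:pattern}(2). So we may assume that $h$ is an orientation preserving immersion apart from twofold winding along a submanifold $\Sigma$.

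The inclusion of $\Sigma$ into $W\subset\R^n$ is strictly short for a large constant multiple of the metric induced by $h$. By Nash's twisting construction in codimension two \cite{Na}, it is isotopic in the interior of $W$ to a smooth, nearly isometric embedding. Extend this isotopy to $W$ and adjust it on a tubular neighborhood so that it respects the normal metrics. After precomposing $h$ with the resulting diffeomorphism, the form $\theta''=dh$ satisfies, near $\Sigma$,
\[
K(\theta'')\le2^{n+1},\qquad|\nabla\theta''|\le C|\theta''|/\operatorname{dist}(\cdot,\Sigma),
\]
and $|\theta''|$ is nearly constant. Put $\theta''=\theta'$ on $U\setminus W$. The structures $\Phi_{\theta'}$ and $\Phi_{\theta''}$ are homotopic relative to $U\setminus W$.

(e) \emph{The new tiling.} Divide $U$ into dyadic cubes, with side ratio at most $2$ between neighbors, as follows. The cubes meeting $\partial U$ are $A$ times smaller than the small cubes. Here $A=A(n)$ is a power of two so large that the first ten layers lie in the collar and satisfy the gradient bound in (T3). Within the collar let the sides decrease to a tiny common value, and use this value in the rest of $U$.

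Give these cubes the scales in (T3). Label as general those within a fixed large number of steps of $\Sigma$; they satisfy (T2) by $(*)$. The others are Euclidean, and satisfy the gradient bound in (T3) and condition (T4).

These choices can be made uniformly. Indeed, the input of (c) consists of a family of blocks from a finite list, together with the matrices on the blocks and the values of $a$, which range over a compact set. A choice of the forms on the free edges, of $\theta''$, and of the partition works for all nearby inputs: add to $\theta''$ the small change in $\theta'$. So finitely many choices suffice. They give a bound $K_2\ge K_1$ for $K(\theta'')$ and a bound for the sizes of all homotopies in (c) and (d). They also give constant lower bounds for the relative sides and scales of the new cubes. Transferring the homotopies to $\ph_Q$ makes an error $O(1/\ell)$, which is admissible in (T2) and (T3) for large $T$.

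The new tiling consists of the cubes just constructed, the small cubes outside the sets $U$, and the small cubes of the Euclidean region. For the last of these, (T3) and (T4) follow from Part 1, since there the error is at most $C(L)\ell^{-3/4}$.

It remains to check the scale ratios in (T1). Between general small cubes they are at most $1+\eps_1$. Across $\partial U$ and near $\Sigma$ they are bounded in terms of $N$, $A$, and $\mu$. At the boundary of the Euclidean region of Part 1 they are bounded in the same terms, because $b\le a\le4b$ there. None of these bounds involves $A'$ or $B$. So we can fix $A'$ to exceed them all. The inequalities in (1) hold if $L$ is large, the cubes in $U$ are small, $\gamma$ is small, and $T$ is large.

\smallskip
Finally, consider the boundary of the region. All operations above are local. Use in Part 1 only cubes more than $10$ steps from the boundary, and in Part 2 only cubes contained in old cubes more than $25$ steps from it. The non-outer cubes are then treated as described. On an outer cube the normalized size stays bounded by a constant. Its normalized volume changes by $O(\ell^{-\gamma})$: the diffeomorphisms of Part 1 have bounded derivative and move points by $O(\ell^{-\gamma})r$, the cutoff homotopies are small, and the fluxes in Part 2 are $O(1/\ell)$ relative to the cubes involved. This gives (2).
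\end{proof}

\section{Proof of Theorem \ref{thm:realization}}\label{sec:proof}

Let $\beta>0$ be small. In this section, constants $C$ are independent of $T$, and the constants in $O(\beta)$ depend only on $n$.

\emph{Step 1: Iteration.} Start with the tiling by the original cubes of $X$. In each round, first remove the cubes of scale less than $T$, then apply Proposition \ref{prop:tiling} to the rest, and then remove the outer cubes. The removed cubes are called \emph{final}. The scales decrease geometrically, so the process is locally finite and the final cubes partition $X$.

We claim that every outer cube has scale at most $(A')^{31}T$. By induction, a new cube which meets an outer cube of the previous round has scale at most $(A')^{32-40}T<T$. So it is removed at the start of the next round. Hence each cube meeting the boundary of the region treated in a round meets a cube of the same generation with scale less than $T$. The claim follows from (T1). We also see that final cubes which meet belong to the same or to consecutive generations.

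Consequently, every final cube has a scale between $T^{1-\beta}$ and $CT$. For large $T$, we obtain
\begin{equation}\label{eq:final}
\text{size on }Q\le T^{1+O(\beta)},\qquad\int_Q\ph(\omega)\ge T^{n-O(\beta)},
\end{equation}
where the size is computed after rescaling $Q$ to unit side. The sides of neighboring final cubes have ratio at most $T^{O(\beta)}$.

\emph{Step 2: The faces.} Let $S$ be the union of the boundaries of the final cubes. Divide $S$ into dyadic cells so that neighbors have side ratio at most $2$ and each $\partial Q$ contains at most $T^{O(\beta)}$ cells. On all cells the size is at most $\ell_0=T^{1+O(\beta)}$.

Apply Lemma \ref{lem:refine} to all cells in order of dimension, and subdivide them $L$-fold. This replaces a size bound $\ell$ by $B_1\ell/L$, where $B_1$ does not depend on $L$. The flux through each $(n-1)$-cell is at most $C\ell^{n-1}$. Fix $L$ so large that $B_1\le(L/B_1)^\beta$. Repeat until the size bound falls below a constant, determined by the thresholds $t_0$, and extend the homotopies over the final cubes.

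If there are $k$ repetitions, then $B_1^k\le\ell_0^\beta$ and $L^k\le\ell_0^{1+\beta}$. So in the end each $\partial Q$ consists of at most
\[
\nu=T^{n-1+O(\beta)}
\]
cells, on each of which $\ph$ has size at most $C$. The volume of $Q$ has changed by at most $\nu$, after increasing the constant in $O(\beta)$. The size on $Q$ itself is bounded in terms of $T$.

\emph{Step 3: Shadowing.} In each final cube, pull back by a map which collapses a collar onto the boundary. Triangulate $X$ with bounded geometry by subdividing the cells of $S$ barycentrically and letting the simplices shrink rapidly away from $S$. We can do this so that $\ph$ has size at most $C$ on each simplex, and so that the final cubes have finitely many triangulations up to similarity. This finite number depends on $T$.

Let $q\colon\mathcal M_N\to(\Lambda V,d_1)$ be a minimal model. Apply Theorem \ref{thm:shadow} to $\ph q$, with $m_N=mq$. We get a map $g$, homotopic to $f$, which is $C$-Lipschitz on each simplex, together with a bounded homotopy from $g^*m_N$ to $\ph q$.

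Realize $N$ as a smooth semialgebraic submanifold of a Euclidean space. After a bounded regular subdivision, the image of each simplex is very small. Move the images of the vertices, one at a time, to nearby points of a fixed finite subset of $N$, keeping each of them away from the affine spans of the previously chosen vertices in the faces opposite to it. Bounded valence allows this with uniform constants. Replace $g$ by the simplexwise affine map followed by the nearest point projection to $N$. This is a bounded homotopy. Afterwards $g$ embeds every simplex smoothly, by a map from a finite list independent of $T$.

\emph{Step 4: Branched coverings.} Choose a cocycle $\omega'\in\mathcal M_N$ with $q(\omega')-\omega$ exact. By Stokes' theorem,
\[
\int_Qg^*m_N(\omega')=\int_Q\ph(\omega)+O(\nu).
\]
The map $g|_{\partial Q}$ is at most $C\nu$-to-one. Any two generic points of $N$ are joined by a path which crosses each $(n-1)$-simplex in our finite list at most $C$ times. So the degree function of $g|_Q$ has oscillation $O(\nu)$. By \eqref{eq:final},
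\[
\deg(g|_Q,y)\ge T^{n-O(\beta)}-C\,T^{n-1+O(\beta)}\qquad\text{for all }y\notin g(\partial Q).
\]

Fix $\beta$ small and then $T$ large. Since $N$ is simply connected, Proposition \ref{prop:branched}(a) applies to every $g|_Q$. Up to similarities of the domain there are only finitely many such maps, and the list depends only on $N$ and $C_0$. For each member of the list choose one Lipschitz map, homotopic to it relative to the boundary, whose Jacobian has a positive lower bound. Let $K$ be the largest of their distortions.

These maps fit together along $S$ to a locally Lipschitz map $X\to N$, homotopic to $f$, which has positive Jacobian and distortion at most $K$ almost everywhere. This proves Theorem \ref{thm:realization}. \qed

\begin{thebibliography}{99}

\bibitem{BGM} A.~Berdnikov, L.~Guth, and F.~Manin. Degrees of maps and multiscale geometry. \emph{Forum Math. Pi}, 12, 2024. arXiv:2207.12347.

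\bibitem{BM} A.~Berdnikov and F.~Manin. Scalable spaces. \emph{Invent. Math.}, 229, 2022. arXiv:1912.00590.

\bibitem{BW} J.~Block and S.~Weinberger. Aperiodic tilings, positive scalar curvature, and amenability of spaces. \emph{J. Amer. Math. Soc.}, 5, 1992.

\bibitem{BH} M.~Bonk and J.~Heinonen. Quasiregular mappings and cohomology. \emph{Acta Math.}, 186, 2001.

\bibitem{Bo} B.~H. Bowditch. Bilipschitz triangulations of riemannian manifolds. Preprint, 2020.

\bibitem{DPT} G.~C. David, P.~Pankka, and J.~T. Tyson. The Heinonen--Semmes problems after thirty years. arXiv:2510.19179.

\bibitem{DP} D.~Drasin and P.~Pankka. Sharpness of Rickman's Picard theorem in all dimensions. \emph{Acta Math.}, 214, 2015.

\bibitem{Ed} A.~L. Edmonds. Deformation of maps to branched coverings in dimension three. \emph{Math. Ann.}, 245, 1979.

\bibitem{EM} Y.~Eliashberg and N.~M. Mishachev. Wrinkling of smooth mappings and its applications. I. \emph{Invent. Math.}, 130, 1997.

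\bibitem{GrOka} M.~Gromov. Oka's principle for holomorphic sections of elliptic bundles. \emph{J. Amer. Math. Soc.}, 2, 1989.

\bibitem{HS} S.~Halperin and J.~Stasheff. Obstructions to homotopy equivalences. \emph{Adv. Math.}, 32, 1979.

\bibitem{HP} S.~Heikkil\"a and P.~Pankka. De Rham algebras of closed quasiregularly elliptic manifolds are Euclidean. \emph{Ann. of Math.}, 201, 2025. arXiv:2302.11440.

\bibitem{Hi} M.~W. Hirsch. On imbedding differentiable manifolds in euclidean space. \emph{Ann. of Math.}, 73, 1961.

\bibitem{Ka} I.~Kangasniemi. Conformally formal manifolds and the uniformly quasiregular non-ellipticity of $(\bS^2\times\bS^2)\#(\bS^2\times\bS^2)$. \emph{Adv. Math.}, 393, 2021. arXiv:2008.10669.

\bibitem{Ma} F.~Manin. Plato's cave and differential forms. \emph{Geom. Topol.}, 23, 2019. arXiv:1801.00335.

\bibitem{MP} F.~Manin and E.~Prywes. On elliptic and quasiregularly elliptic manifolds. arXiv:2410.19121.

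\bibitem{Mo} J.~M. Montesinos. 4-manifolds, 3-fold covering spaces and ribbons. \emph{Trans. Amer. Math. Soc.}, 245, 1978.

\bibitem{Na} J.~Nash. $C^1$ isometric imbeddings. \emph{Ann. of Math.}, 60, 1954.

\bibitem{PW} P.~Pankka and J.-M. Wu. Quasiregular cobordism theorem. arXiv:1904.09095.

\bibitem{Pe} K.~Peltonen. On the existence of quasiregular mappings. \emph{Ann. Acad. Sci. Fenn. Ser. A I Math. Dissertationes}, 85, 1992.

\bibitem{PZ} R.~Piergallini and D.~Zuddas. Branched coverings of $\C P^2$ and other basic 4-manifolds. \emph{Bull. Lond. Math. Soc.}, 53, 2021.

\bibitem{Pr} E.~Prywes. A bound on the cohomology of quasiregularly elliptic manifolds. \emph{Ann. of Math.}, 189, 2019.

\bibitem{Ri} S.~Rickman. Simply connected quasiregularly elliptic 4-manifolds. \emph{Ann. Acad. Sci. Fenn. Math.}, 31, 2006.

\end{thebibliography}

\end{document}
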